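\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\sys}{\mathrm{sys}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}

\title[Large systoles and optimal spectral gaps]{Surfaces with large systoles, optimal spectral gaps and optimal diameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct closed hyperbolic surfaces $S_g$, one in each large genus $g$, with
$$\sys(S_g)\geq(1-o(1))\log g,\qquad \lambda_1(S_g)\to\tfrac14,\qquad \diam(S_g)=(1+o(1))\log g.$$
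The last two asymptotics are best possible. More generally, every closed hyperbolic surface has covers of all large degrees with these properties, the spectral bound applying to the new eigenvalues. The proof removes the short geodesics of a random cover by a switching operation under which the spectral gap is stable.
\end{abstract}

\section{Introduction}

Let $S$ be a closed orientable hyperbolic surface of genus $g$. Write $\sys(S)$ for the least length of a closed geodesic and $\lambda_1(S)$ for the least positive Laplace eigenvalue. Area comparisons and the theorems of Huber \cite{Hub} and Cheng \cite{Che} give
\begin{equation}\label{trivial}
\sys(S)\leq 2\log g+O(1),\quad \diam(S)\geq\log g,\quad \lambda_1(S)\leq\tfrac14+O\big((\log g)^{-2}\big).
\end{equation}

Each inequality has its own extremal problem. Brooks \cite{Br} and Buser--Sarnak \cite{BS} used congruence surfaces to obtain logarithmic systoles, with constant $4/3$, along sparse sequences of genera. For all large genera, the constant was raised from $19/120$ \cite{KS} to $2/9$ \cite{LP}, and then to $1$ by Cai \cite{Cai}. Budzinski--Curien--Petri \cite{BCP} showed that the least diameter is asymptotic to $\log g$; see also \cite{MaP} and the work on finite covers referred to in \cite{Cai}. Hide--Magee \cite{HM} found surfaces with $\lambda_1\to1/4$. This is now known for suitable covers of a fixed surface \cite{LM}, for Weil--Petersson random surfaces \cite{AM}, and for uniformly random covers \cite{MPvH}.

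The known solutions of these problems come from different constructions. The two random models just mentioned have systoles that are bounded in probability \cite{MiP,PZ}. Congruence surfaces would have both a logarithmic systole and $\lambda_1\geq1/4$ under Selberg's eigenvalue conjecture, but the Kim--Sarnak bound \cite{Kim} gives only $975/4096$. To our knowledge, no sequence with $\sys\geq c\log g$ and $\lambda_1\to1/4$ was known unconditionally, for any $c>0$.

We show that all three properties can be had at once, in every large genus and in every commensurability class. For a finite cover $Y\to X$, let $\lambda^{\rm new}(Y)$ be the least eigenvalue on the orthogonal complement of the functions lifted from $X$.

\begin{theorem}\label{main}
For every closed orientable hyperbolic surface $X$ there is a constant $C$ with the following property. If $n$ is sufficiently large and $C\log\log n\leq t\leq\log n$, then $X$ has a connected cover $Y$ of degree $n$ with
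$$\sys(Y)\geq\log n-t,\qquad \diam(Y)\leq\log n+t,\qquad \lambda^{\rm new}(Y)\geq\frac14-\Big(\frac{C\log\log n}{t}\Big)^2.$$
\end{theorem}

\begin{corollary}\label{genus}
In every sufficiently large genus $g$ there is a closed arithmetic hyperbolic surface $S_g$, such that
$$\liminf_{g\to\infty}\frac{\sys(S_g)}{\log g}\geq1,\qquad \lim_{g\to\infty}\frac{\diam(S_g)}{\log g}=1,\qquad \lim_{g\to\infty}\lambda_1(S_g)=\frac14.$$
\end{corollary}

Indeed, the Bolza surface is arithmetic, has genus $2$, and has $\lambda_1>3$ \cite{Jen}. Apply Theorem \ref{main} to it with $n=g-1$ and $t=(\log\log n)^2$, and use \eqref{trivial}.

Other choices of $t$ are also of interest. Taking $t$ to be a large multiple of $\log\log n$ gives $\sys\geq\log g-O_\varepsilon(\log\log g)$, an error term of the same order as in \cite{Cai}, together with $\diam\leq\log g+O_\varepsilon(\log\log g)$ and $\lambda_1\geq1/4-\varepsilon$. Taking $t=\varepsilon\log n$ gives $|\lambda_1-1/4|\leq(\log g)^{-2+o(1)}$.

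We do not improve the constant for the systole considered on its own, and we do not obtain the exact inequality $\lambda_1\geq1/4$.

\subsection{Graph-theoretic motivation}
The graphs of Lubotzky--Phillips--Sarnak \cite{LPS} have logarithmic girth and an optimal spectral gap. The second property rests on the Ramanujan bound for holomorphic forms, whose counterpart for surfaces is Selberg's conjecture. We follow a combinatorial route instead. Exchanging distant edges to avoid short cycles goes back to Erd\H{o}s--Sachs \cite{ES}. Alon \cite{Al} and Paredes \cite{Par} showed that suitable sparse modifications of a regular graph nearly preserve its spectral gap, and Paredes used this to remove short cycles.

For surfaces, a cover is given by permutations satisfying a relation, which an exchange of edges would destroy. As in Louder--Magee \cite{LM}, we avoid the relation by factoring through a free group. This plays the role of the long pants decomposition in \cite{Cai}. However, it distorts lengths by an unbounded factor, so the girth, spectrum and diameter of the resulting graph do not give the required bounds for the surface. All our estimates must therefore be made in terms of hyperbolic balls.

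\subsection{Proof strategy}
We start with a random cover, which has a nearly optimal gap by a theorem of Chen--Garza-Vargas--Tropp--van Handel \cite{CGTvH}. Only a small proportion of the edges of its graph lie on short geodesics (Section 2).

We then permute the endpoints of three edges at a time. With three edges, an appropriate choice creates no short geodesic at all (Section 3).

A short geodesic segment in the modified cover consists of boundedly many old segments joined across a small set. This bounds the effect of the modification on the spectrum (Section 4).

Finally, a second round of switchings, chosen at random, gives every point many nearby shortcuts. These bring the diameter down to $\log n+t$ (Section 5).

\subsection{Conventions}
Put
$$\tau=\lfloor t/30\rfloor,\qquad \eta=e^{-2\tau},\qquad R=\log n-3\tau.$$
The symbol $\Lambda$ denotes a power of $\log n$, possibly different at each occurrence. Its exponent depends only on $X$, and not on $C$. We take $C$ so large that each of the finitely many $\Lambda$'s below is at most $e^{\tau/10}$. All $o(1)$ terms are uniform in $t$.

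\section{The random model}

\subsection{Covers and permutations}
Write $X=\Gamma\backslash\H^2$. Fix $o\in\H^2$, its Dirichlet domain $\mathcal D$, and an integer $D\geq\diam(X)$. Set
$$|\gamma|=d(o,\gamma o),\qquad B(r)=\{\gamma\in\Gamma:|\gamma|\leq r\}.$$
Comparing areas gives $|B(r)|\asymp e^r$.

A right action $\rho$ of $\Gamma$ on $[n]=\{1,\dots,n\}$ defines the cover
$$Y_\rho=([n]\times\H^2)/\big((x\gamma,z)\sim(x,\gamma z)\big).$$
Regard $\rho(\gamma)$ as the matrix acting by $(\rho(\gamma)f)(x)=f(x\gamma)$. For a finite set $S$ put $\rho(S)=\sum_{\gamma\in S}\rho(\gamma)$. Let $\|\cdot\|_0$ be the operator norm on the vectors in $\C^n$ of sum zero. For $z,z'\in\mathcal D$ define
$$S_{z,z'}=\{\gamma:d(z,\gamma z')\leq\tau-2D\}\subset B(\tau),\qquad I(\rho)^2=\iint_{\mathcal D\times\mathcal D}\|\rho(S_{z,z'})\|_0^2\,dz\,dz'.$$

\begin{lemma}\label{dict}
\leavevmode
\begin{enumerate}
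\item If no element of $B(R)\setminus\{1\}$ has a fixed point, then $\sys(Y_\rho)\geq R-2D$.
\item If $xB(r)=[n]$ for every $x$, then $Y_\rho$ is connected and $\diam(Y_\rho)\leq r+2D$.
\item If $I(\rho)\leq\Lambda e^{\tau/2}$, then $\lambda^{\rm new}(Y_\rho)\geq\frac14-O\big((\log\log n/\tau)^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A closed geodesic of length $\ell$ is represented by some $\gamma\neq1$ with a fixed point in $[n]$. After conjugation its axis meets $\mathcal D$, so $|\gamma|\leq\ell+2D$. This proves (1). For (2), every point of $Y_\rho$ is within $D$ of some $(x,o)$, and $(x\gamma,o)$ is within $|\gamma|$ of $(x,o)$.

For (3), let $\mathcal A$ be the operator of integration over balls of radius $r=\tau-2D$ in the universal cover. New functions are maps from $\mathcal D$ to the vectors of sum zero, and on them $\mathcal A$ has kernel $\rho(S_{z,z'})$. Its norm on new functions is therefore at most $I(\rho)$. By Selberg's transform, $\mathcal A$ multiplies an eigenfunction of eigenvalue $\frac14-\theta^2$, $0\leq\theta\leq\frac12$, by
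$$2\sqrt2\int_{-r}^r\cosh(\theta u)\sqrt{\cosh r-\cosh u}\,du\ \gg\ e^{(1/2+\theta)\tau}.$$
The lower bound comes from $u\in[r-2,r-1]$. For a new eigenfunction we conclude that $e^{\theta\tau}\leq\Lambda$.
\end{proof}

\subsection{Passing to a free group}
Let $F=\langle s_1,s_2\rangle$ be free. Its elements are viewed as reduced words in the four \emph{letters} $s_i^{\pm1}$. The next lemma is a quantitative form of Baumslag's argument \cite{Bau}; compare \cite{LM}.

\begin{lemma}\label{free}
There is a homomorphism $\phi:\Gamma\to F$ which is injective on $B(2\log n)$ and sends this ball to words of length $O((\log n)^2)$.
\end{lemma}

\begin{proof}
Embed $\Gamma$ in the genus two surface group $F*_{\zeta=\zeta'}F'$, where $F'$ is a copy of $F$ and $\zeta=[s_1,s_2]$. The elements of $B(4\log n)$ have word length at most $r=O(\log n)$ in this group. Let $m=r+1$. Define $\phi$ to be the identity on $F$ and the map $v'\mapsto\zeta^mv\zeta^{-m}$ on $F'$. The length bound is clear.

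Let $\gamma\neq1$ have word length at most $r$. If it lies in $F$ or $F'$, then $\phi(\gamma)\neq1$. Otherwise it is an alternating product of factors outside $\langle\zeta\rangle$, each of length at most $r$. In $\phi(\gamma)$ these factors are separated by powers $\zeta^{\pm m}$.

Distinct translates of the axis of $\zeta$ in the Cayley tree share at most one edge. Hence, for such a factor $u$, reducing $\zeta^{\pm m}u\zeta^{\mp m}$ removes at most $r+1$ letters from either power. Each power has $4m>2(r+1)$ letters, so part of it survives in $\phi(\gamma)$. Thus $\ker\phi\cap B(4\log n)=\{1\}$, which gives injectivity.
\end{proof}

Fix this $\phi$. A right action $\sigma$ of $F$ on $[n]$ gives the action $\rho=\sigma\circ\phi$ of $\Gamma$. It also gives a Schreier graph $\G$. For a letter $s$, its \emph{$s$-edges} are the edges $x\to xs$, with tail $x$ and head $xs$. Traversed backwards, an $s$-edge is an $s^{-1}$-edge.

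A vertex and a word determine a path in $\G$, labelled by that word. The path is \emph{simple} if its vertices are distinct. It is a \emph{cycle} if it is nonempty and closed, with no other repeated vertex.

\subsection{The initial cover}
Let $\lambda$ be the regular representation of $F$. We use two results from the literature. The first is Haagerup's inequality \cite{Haa}, which gives
\begin{equation}\label{haag}
\|\lambda(S)\|\leq(l+1)^2\sqrt{|S|}
\end{equation}
for every set $S$ of words of length at most $l$. The second is an effective form of strong convergence.

\begin{theorem}[{\cite[Theorem 3.9]{CGTvH}}]\label{strong}
Let $\sigma$ be a uniformly random action of $F$ on $[n]$. Let $P\in M_2(\C)\otimes\C[F]$ be self-adjoint and supported on words of length at most $l$, and let $K$ be the sum of the norms of its coefficients. For $0<\varepsilon\leq K$,
$$\P\big(\|\sigma(P)\|_0>\|\lambda(P)\|+\varepsilon\big)\ll\frac1n\Big(\frac{Kl}{\varepsilon}\Big)^8\log\frac{eK}{\varepsilon},$$
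with an absolute implied constant.
\end{theorem}

\begin{proposition}\label{init}
Let $W$ be a set of words and $\omega$ a probability measure on words, all of length at most $(\log n)^3$. There is an action $\sigma_0$, with graph $\G_0$ and $\rho_0=\sigma_0\circ\phi$, such that:
\begin{enumerate}
\item $I(\rho_0)\leq\Lambda e^{\tau/2}$, and $\|\rho_0(B(r))\|_0\leq\Lambda e^{r/2}$ for all integers $0\leq r\leq\frac1{15}\log n$;
\item at most $\Lambda|W|$ edges lie on cycles with label in $W$;
\item the path with a uniformly random initial vertex and an independent label of law $\omega$ is simple with probability at least $1-\Lambda/n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\sigma$ uniformly at random. Let $S\subset B(\frac1{15}\log n)$ be nonempty, so $|S|\leq n^{1/10}$. Apply Theorem \ref{strong}, with $\varepsilon=\sqrt{|S|}$, to the off-diagonal matrix with entries $\sum_{\gamma\in S}\phi(\gamma)$ and its adjoint. On the exceptional event use $\|\rho(S)\|\leq|S|$. Since $\phi$ is injective on $S$, \eqref{haag} gives
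$$\E\|\rho(S)\|_0^2\leq\Lambda|S|+\Lambda|S|^6/n\leq\Lambda|S|.$$
This applies to the balls in (1) and to all the sets $S_{z,z'}$.

Next expose the path with a given initial vertex and a given label of length $l$, one edge at a time. Until a vertex repeats, each step uses an unexposed edge, because the label is reduced. Such a step reaches any specified vertex with probability at most $1/(n-l)$. So the path is a cycle with probability at most $2/n$, and it fails to be simple with probability at most $2l^2/n$.

Thus each of the $O(\log n)$ required bounds holds in expectation. After enlarging $\Lambda$, Markov's inequality shows that they can hold simultaneously.
\end{proof}

\section{Short cycles and switchings}

Let $W_*\subset W$ be sets of words of length at most $(\log n)^3$. Assume that both contain the letters and are closed under taking inverses and subwords, including the empty word. Assume also that
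\begin{equation}\label{sizes}
|W_*|\leq\Lambda e^\tau,\qquad |W|\leq\Lambda ne^{-3\tau}.
\end{equation}
These sets will be specified in Section 5.

\subsection{Switching three edges}

\begin{definition}[Short cycles and distant edges]
A cycle is \emph{short} if its label is in $W$. An edge is \emph{bad} if it lies on a short cycle.

Let $\widehat W$ consist of the products $vu$ for which $W$ contains a word $uwv$, written without cancellation. Two edges are \emph{distant} if no element of $\widehat W$ carries an endpoint of one to an endpoint of the other.
\end{definition}

The set $\widehat W$ is symmetric, contains $W$, and has at most $\Lambda|W|$ elements. In a graph without short cycles, every path with label in $W$ is simple.

Let $e_i=(x_i\to y_i)$, $i\in\Z/3\Z$, be three $s$-edges. To \emph{switch} them is to replace them by the $s$-edges $x_i\to y_{i+1}$. The result is again a Schreier graph of $F$.

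\begin{lemma}\label{switch}
Suppose that $e_0,e_1,e_2$ are pairwise distant and that $e_1,e_2$ are not bad. After switching, no short cycle contains one of the three new edges.
\end{lemma}

\begin{proof}
Suppose that a short cycle $c$ does. Deleting the new edges cuts $c$, viewed as a circle, into arcs of the old graph. Each arc has label in $\widehat W$, including an arc through the base point of $c$. Hence the two ends of each arc belong to the same pair $\{x_i,y_i\}$.

If these three pairs are collapsed to points, the new edges form a triangle. Since $c$ uses each edge at most once, it goes once around this triangle. After reversing $c$ if necessary, it therefore consists of three pieces. The $i$-th piece is the new edge $x_{i-1}\to y_i$ followed by an old arc from $y_i$ to $x_i$.

The base point is interior to at most one piece. So for some $i\in\{1,2\}$ the $i$-th piece is a subpath of $c$, and its label is in $W$. Replace its first edge by $e_i$. This gives a cycle of the old graph with the same label, so $e_i$ was bad, a contradiction.
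\end{proof}

\subsection{Runs of switchings}
Start from a graph with at most $\eta n$ bad edges, and fix a list of at most $2\eta n$ distinct edges, called \emph{targets}. A \emph{run} goes through this list in order. Each target $e_0$ is either skipped or switched with two \emph{auxiliary} edges $e_1,e_2$ of the same label, which must form an admissible pair.

\begin{definition}[Admissible pairs]
A vertex is \emph{marked} if it is an endpoint of any target, or of an auxiliary edge already used. The pair $(e_1,e_2)$ is \emph{admissible} if, in the current graph, the hypotheses of Lemma \ref{switch} hold and no element of $W_*$ carries an endpoint of $e_1$ or $e_2$ to a marked vertex.
\end{definition}

In particular, each target is still present when its turn comes, and an edge created by the run is never removed. We call the created edges \emph{new}.

\begin{lemma}\label{adm}
At each step of a run, a proportion $1-o(1)$ of the $n^2$ pairs is admissible.
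\end{lemma}

\begin{proof}
By Lemma \ref{switch}, the number of bad edges never increases. There are at most $12\eta n$ marked vertices. The proportion of excluded pairs is therefore $O(|\widehat W|/n+\eta+\eta|W_*|)$, which is $o(1)$ by \eqref{sizes}.
\end{proof}

\begin{lemma}\label{two}
Suppose that a run ends in a graph without short cycles, and consider a path in that graph with label in $W_*$. The subpath between two consecutive new edges begins and ends at endpoints of targets. In particular, the path contains at most two new edges.
\end{lemma}

\begin{proof}
Let the subpath go from $x$ to $y$. Its edges were present throughout the run. Suppose that $x$ is an endpoint of an auxiliary edge $e$.

The vertex $y$ is an endpoint of a target or of an auxiliary edge. Admissibility of $e$ excludes a target. It also excludes an auxiliary edge other than $e$, if we apply it at the time when the later of the two was chosen. So $y$ is an endpoint of $e$.

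The edge $e$ was not bad, so it is not a loop, and $x$ lies on exactly one new edge. The whole path is simple, so $y\neq x$. The new edge at $x$ enters $x$ with the same letter as $e$ does when traversed from $y$ to $x$. Thus $e$ followed by the subpath was a short cycle when $e$ was chosen. This is a contradiction.

The same argument applies to $y$. Finally, every new edge has an endpoint on an auxiliary edge, so it cannot be the middle one of three consecutive new edges.
\end{proof}

\section{Stability of the spectral gap}

For $S\subset F$, write $[S]$ for the set of all prefixes of its elements. It is the subtree of the Cayley tree spanned by $S$ and $1$.

\begin{proposition}\label{stable}
Let $\sigma_0$ be as in Proposition \ref{init}. Let $\sigma$ be another action, with graph $\G$ and $\rho=\sigma\circ\phi$. Let $U$ be the set of endpoints of the edges lying in just one of $\G_0$ and $\G$. Suppose that $|U|\leq ne^{-\tau}$, and that every path in $\G$ with label in $\phi(B(\tau))$ has at most eight edges outside $\G_0$. Then $I(\rho)\leq\Lambda e^{\tau/2}$.
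\end{proposition}

\begin{proof}
We first compare subdivisions of words with subdivisions of geodesics. Put
$$P=[\phi(B(2D+1))],\qquad V(r)=P^{-1}\phi(B(r+2D))P,$$
so that $|P|\leq\Lambda$. For $\gamma\in B(\tau)$, divide the segment $[o,\gamma o]$ into $\tau$ equal parts. Choose $1=\gamma_0,\dots,\gamma_\tau=\gamma$ with $\gamma_io$ within $D$ of the $i$-th division point. Then $|\gamma_i^{-1}\gamma_j|\leq|i-j|+2D$.

The tree geodesics from $\phi(\gamma_i)$ to $\phi(\gamma_{i+1})$ form a walk from $1$ to $\phi(\gamma)$. It visits all prefixes of $\phi(\gamma)$, and the first visits occur in order. Hence each prefix $v$ lies in $\phi(\gamma_{i(v)})P$, with $i(v)$ nondecreasing in $v$. It follows that for nonoverlapping subwords $w_0,\dots,w_j$ of $\phi(\gamma)$ there are integers $r_i\geq0$ with
\begin{equation}\label{subdiv}
w_i\in V(r_i),\qquad r_0+\dots+r_j\leq\tau.
\end{equation}

For $0\leq r\leq\tau$, consider the symmetric matrix
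$$M_r=\sum_{p,p'\in P}\sigma_0(p^{-1})\,\rho_0(B(r+2D))\,\sigma_0(p').$$
It dominates $\sigma_0(V(r))$ entry by entry. It multiplies constants by at most $\Lambda e^r$, and $\|M_r\|_0\leq\Lambda e^{r/2}$. A unit vector supported on $U$ has a constant component of norm at most $\sqrt{|U|/n}\leq e^{-\tau/2}$. Writing $\Pi$ for the coordinate projection onto $U$, we get
\begin{equation}\label{small}
\|M_r\Pi\|=\|\Pi M_r\|\leq\Lambda\big(e^{r/2}+e^{r-\tau/2}\big)\leq\Lambda e^{r/2}.
\end{equation}

Let $J$ be the adjacency matrix of the edges of $\G$ outside $\G_0$. Then $J=\Pi J\Pi$ and $\|J\|\leq4$.

Fix $S\subset B(\tau)$. For $\gamma\in S$ and a vertex $x$, compare the two paths from $x$ with label $\phi(\gamma)$. If they differ, then the path in $\G_0$ visits $U$, and the path in $\G$ has between one and eight edges outside $\G_0$. Cut the first path at a visit to $U$, and the second at these edges. The labels of the pieces and of the cut edges determine $\phi(\gamma)$, and hence $\gamma$. By \eqref{subdiv}, the absolute values of the entries of $\rho(S)-\rho_0(S)$ are therefore bounded by the entries of
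$$\sum_{r_0+r_1\leq\tau}M_{r_0}\Pi M_{r_1}+\sum_{j=1}^8\ \sum_{r_0+\dots+r_j\leq\tau}M_{r_0}JM_{r_1}\cdots JM_{r_j}.$$
There are at most $\Lambda$ terms, and each has norm at most $\Lambda e^{\tau/2}$ by \eqref{small}. So $\|\rho(S)-\rho_0(S)\|\leq\Lambda e^{\tau/2}$. Apply this to the sets $S_{z,z'}$ and use the bound for $I(\rho_0)$.
\end{proof}

\section{Random shortcuts and proof of Theorem \ref{main}}

Put $k=\lceil\log n\rceil$. We will use the following tail bound several times.

\begin{lemma}\label{tail}
Suppose that events are revealed in sequence, and that the $i$-th has conditional probability at most a number $p_i$ given the past. If $\sum p_i=o(k)$, then with probability at least $1-n^{-3}$ fewer than $k/10$ of them occur.
\end{lemma}

\begin{proof}
At least $m$ of them occur with probability at most $(\sum p_i)^m/m!\leq(e\sum p_i/m)^m$. Take $m=\lceil k/10\rceil$.
\end{proof}

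\subsection{Choice of words}
The choices in this subsection do not involve any action on $[n]$.

Let $r_*=\lceil(\log n+\tau)/20\rceil\leq\frac1{15}\log n$. Let $\mu$ be the law of a product of $20$ independent uniform elements of $B(r_*)$, and let $\nu$ be uniform on $B(3\tau)$. Both measures are symmetric, and $\phi$ is injective on their supports.

Let $K$ be the set of words $v$ with
$$(\mu+\nu)\{\gamma:v\text{ is a prefix of }\phi(\gamma)\}>1/\log n.$$
Then $1\in K$ and $|K|\leq\Lambda$, so some $h\in B(\tau)$ has $\phi(h)\notin KK^{-1}$. Let $p$ be the longest prefix of $\phi(h)$ in $K$. Write $\phi(h)=psq$ without cancellation, where $s$ is a letter. By construction,
\begin{equation}\label{light}
ps\notin K,\qquad q^{-1}s^{-1}\notin K.
\end{equation}
Define $u_\alpha=\phi(\alpha)p$ and $v_\gamma=q\phi(\gamma)q^{-1}$. These satisfy
\begin{equation}\label{concat}
u_\alpha\,s\,v_\gamma\,s^{-1}u_\beta^{-1}=\phi(\alpha h\gamma h^{-1}\beta^{-1}).
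\end{equation}

\begin{lemma}\label{sides}
The set $A$ of $\alpha\in B(3\tau)$ for which $u_\alpha$ does not end with $s^{-1}$ has $\nu(A)=1-o(1)$. With $\mu$-probability $1-o(1)$, the word $v_\gamma$ neither begins with $s^{-1}$ nor ends with $s$.
\end{lemma}

\begin{proof}
The word $u_\alpha$ ends with $s^{-1}$ exactly when $ps$ is a prefix of $\phi(\alpha^{-1})$. So \eqref{light} gives the first statement.

The word $v_\gamma$ begins with $s^{-1}$ exactly when $q^{-1}s^{-1}$ is a prefix of $\phi(\gamma)q^{-1}$. In that case, either it is a prefix of $\phi(\gamma)$, or it lies on the tree geodesic from $\phi(\gamma)$ to $\phi(\gamma)q^{-1}$. The first possibility has probability $o(1)$ by \eqref{light}. The second leaves at most $\Lambda$ values of $\gamma$, each of mass at most $1/|B(r_*)|$. For the last letter, use $v_\gamma^{-1}=v_{\gamma^{-1}}$.
\end{proof}

Let $T=[\{u_\alpha:\alpha\in A\}]$, so $|TT^{-1}|\leq\Lambda e^{6\tau}$. A greedy choice gives $a_1,\dots,a_{4k}\in B(7\tau)$ for which the translates $\phi(a_j)T$ are disjoint. Put
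$$T_1=\Big[\bigcup_j\phi(a_j)T\Big],\qquad T_2=[\{\phi(a_1),\dots,\phi(a_{4k})\}].$$
Since $|T_2|\leq\Lambda$, we can choose $B_0\subset B(\tau)$ with $|B_0|=10k|T_2|$. Let $T_3=[\phi(B_0)T_2]$. Then $|T_1|\leq\Lambda e^{3\tau}$ and $|T_3|\leq\Lambda$.

Let $W_*$ consist of the letters and all subwords of elements of $\phi(B(\tau))\cup T_3^{-1}T_3$. Let $W$ consist of $W_*$ and all subwords of elements of $\phi(B(R))\cup T_1^{-1}T_1$. All these words have length $O((\log n)^2)$. Since $6\tau\leq R$, the assumptions of Section 3 hold.

\subsection{The first run}
Choose $\sigma_0$ by Proposition \ref{init}, with this $W$ and with $\omega$ the law of $v_\gamma$ under $\mu$. Its graph $\G_0$ has at most $\Lambda|W|\leq\eta n$ bad edges. Take them as targets and switch every one, which is possible by Lemma \ref{adm}. By Lemma \ref{switch}, the resulting graph $\G_1$ has no short cycles. We write $x\cdot_1w$ for the action in $\G_1$, and similarly for other indices.

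Most pairs of vertices are joined in $\G_1$ by a path of the length we need, even if a small set of edges is forbidden.

\begin{lemma}\label{middle}
Let $E$ be a set of at most $3\eta n$ edges of $\G_1$. Let $e,f,e',f'$ be independent uniform $s$-edges of $\G_1$. With probability $1-o(1)$, uniformly in $E$, the head of $e$ is joined to the head of $e'$ by a path in $\G_1$ that avoids $E\cup\{e,f,e',f'\}$ and has label $v_\gamma$ for some $\gamma\in B(20r_*)$.
\end{lemma}

\begin{proof}
The heads $y,y'$ of $e,e'$ are independent and uniform, and they determine these edges. Consider instead $y'=y\cdot_0v_\gamma$, where $\gamma$ has law $\mu$ and is independent of $y,f,f'$. By Proposition \ref{init}(1), this changes the law of $(y,y',f,f')$ in total variation by at most
$$\sqrt n\left(\frac{\|\rho_0(B(r_*))\|_0}{|B(r_*)|}\right)^{20}\leq\Lambda\sqrt n\,e^{-10r_*}\leq\Lambda e^{-\tau/2}.$$
So it suffices to prove the assertion for the new law.

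Take the path in $\G_0$ from $y$ with label $v_\gamma$. Given $\gamma,f,f'$, each of its vertices is uniformly distributed. With probability at least $1-\Lambda\eta$, it therefore avoids $E$, $f$, $f'$ and all edges removed in the first run. By Proposition \ref{init}(3), it is simple with probability $1-o(1)$. In that case it can use $e$ only by beginning with $s^{-1}$, and it can use $e'$ only by ending with $s$. Lemma \ref{sides} completes the proof.
\end{proof}

\subsection{The second run}
Given a set of targets among the $s$-edges of $\G_1$, say that $j$ \emph{serves} a vertex $x$ if, for some $\alpha\in A$, the path in $\G_1$ from $x\cdot_1\phi(a_j)$ with label $u_\alpha$ contains no target and ends at the tail of a target. We call it an \emph{approach path}.

The map $v\mapsto x\cdot_1v$ is injective on $T_1$, because $T_1^{-1}T_1\subset W$. So for fixed $x$, approach paths with different indices $j$ have no common vertex.

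\begin{lemma}\label{targets}
There is a set of at most $2\eta n$ targets such that, for every vertex $x$:
\begin{enumerate}
\item at most $k$ targets have an endpoint in $x\cdot_1W_*$;
\item at least $2k$ indices serve $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make each $s$-edge a target independently with probability $\eta$. The bound on the total number holds with probability $1-o(1)$. Since $\eta|W_*|=o(1)$, Lemma \ref{tail} gives (1) for all $x$ with probability $1-o(1)$.

Fix $x$ and $j$. The $|A|$ candidate paths are simple and have distinct ends. None contains the $s$-edge leaving its end, by the definition of $A$. The number of candidates ending at the tail of a target is binomial, with mean $\eta|A|\gg e^\tau$. The expected number of these which also contain a target is at most $\Lambda\eta^2|A|=o(\eta|A|)$. Hence $j$ serves $x$ with probability $1-o(1)$.

For fixed $x$, these events depend on disjoint sets of $s$-edges, so they are independent. Lemma \ref{tail} and a union bound over $x$ give (2).
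\end{proof}

Fix such a set of targets. For each of them, \emph{propose} two uniform $s$-edges $e_1,e_2$ of $\G_1$, all proposals being independent. Perform the run which switches a target if its proposed edges are still present and form an admissible pair, and skips it otherwise.

Admissible edges always belong to $\G_1$. So by Lemma \ref{adm}, each target is skipped with conditional probability $o(1)$. The final graph $\G_2$ has no short cycles, by Lemma \ref{switch}.

\begin{proposition}\label{connect}
With probability $1-o(1)$, for all vertices $x,y$ there are indices $j,j'$ and $\xi\in B(\log n+9\tau+20)$ such that
$$\big(x\cdot_1\phi(a_j)\big)\cdot_2\phi(\xi)=y\cdot_1\phi(a_{j'}).$$
\end{proposition}

\begin{proof}
Fix $x,y$. By Lemma \ref{targets}, we can choose $k$ approach paths for $x$ and $k$ for $y$ which lead to $2k$ distinct targets. Pair them up to form $k$ \emph{trials}.

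Reveal the four proposed edges of each trial, one trial at a time, and then reveal all other proposals. In each trial, look for a \emph{middle path} as in Lemma \ref{middle}, joining the heads of the edges $e_1$ proposed for its two targets. Take $E$ to consist of all targets, the proposals of earlier trials, and the edges of earlier middle paths. Then $|E|\leq2\eta n+\Lambda$, so the lemma applies.

A trial can be lost in three ways.
\begin{enumerate}
\item No middle path is found. This has conditional probability $o(1)$ in each trial.
\item A proposed edge lies on one of its approach paths, or a proposal revealed later lies on its middle path. There are at most $4\eta n$ proposals. Each hits an approach path or an already chosen middle path with conditional probability at most $\Lambda/n$. One hit affects at most three trials, since the approach paths for $x$, those for $y$, and the middle paths each form an edge-disjoint family.
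\item One of its two targets is skipped. In the order of the run, this has conditional probability $o(1)$ for each of the $2k$ targets.
\end{enumerate}
Apply Lemma \ref{tail} to each kind of event. With probability at least $1-3n^{-3}$, fewer than $k/10+3k/10+k/10<k$ trials are lost.

In a remaining trial, both approach paths and the middle path survive in $\G_2$. Each of the two switchings creates an $s$-edge from the tail of its target to the head of its edge $e_1$. These five pieces join $x\cdot_1\phi(a_j)$ to $y\cdot_1\phi(a_{j'})$. By \eqref{concat}, the product of their labels is $\phi(\xi)$ with $|\xi|\leq8\tau+20r_*$. A union bound over the $n^2$ pairs finishes the proof.
\end{proof}

Fix an outcome with this property. It remains to reach the beginnings of the approach paths inside $\G_2$.

\begin{lemma}\label{trunk}
For every vertex $x$ there is $b\in B_0$ such that $x'=x\cdot_2\phi(b)$ satisfies $x'\cdot_2\phi(a_j)=x'\cdot_1\phi(a_j)$ for all $j$.
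\end{lemma}

\begin{proof}
The map $v\mapsto x\cdot_2v$ embeds the tree $T_3$ in $\G_2$, and all paths in this tree have labels in $W_*$. We claim that it contains at most $8k+1$ edges created by the second run.

Fix one such edge $f$, if there is any, and let $f'$ be another. By Lemma \ref{two}, the path in the tree between $f$ and $f'$ contains no further new edge and ends at an endpoint of a target. This path lies in $\G_1$. Lemma \ref{targets}(1), applied to the two endpoints of $f$, leaves at most $2k$ possible targets. Their endpoints lie on at most $8k$ of the $s$-edges of $\G_2$. This proves the claim.

An edge of the Cayley tree lies in at most $|T_2|$ translates of $T_2$. Since $|B_0|=10k|T_2|$, some translate $\phi(b)T_2\subset T_3$ contains no new edge. This $b$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\rho_2$ be the action of $\Gamma$ given by $\G_2$, and put $Y=Y_{\rho_2}$.

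\emph{Systole.} For $\gamma\in B(R)\setminus\{1\}$, the word $\phi(\gamma)$ is a nonempty element of $W$. Since $\G_2$ has no short cycles, $\gamma$ has no fixed point. Lemma \ref{dict}(1) gives
$$\sys(Y)\geq\log n-3\tau-2D\geq\log n-t.$$

\emph{Diameter.} Given vertices $x,y$, use Lemma \ref{trunk} to move them to $x',y'$ by elements $b,b'\in B_0$. Apply Proposition \ref{connect} to $x',y'$. The element $ba_j\xi a_{j'}^{-1}b'^{-1}$ carries $x$ to $y$ under $\rho_2$, and it lies in $B(\log n+25\tau+20)$. By Lemma \ref{dict}(2), $Y$ is connected and $\diam(Y)\leq\log n+t$.

\emph{Spectral gap.} The two runs perform at most $3\eta n$ switchings. They therefore involve at most $18\eta n\leq ne^{-\tau}$ vertices. By Lemma \ref{two}, a path in $\G_2$ with label in $\phi(B(\tau))$ has at most two edges created by the second run. Removing them leaves at most three paths in $\G_1$ with labels in $W_*$. Each of these has at most two edges created by the first run.

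So the path has at most eight edges outside $\G_0$. Proposition \ref{stable} gives $I(\rho_2)\leq\Lambda e^{\tau/2}$, and Lemma \ref{dict}(3) gives the stated bound for $\lambda^{\rm new}(Y)$ once $C$ is large enough. \qed

\end{document}
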